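\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\rB}{\mathrm B}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Bor}{\operatorname{Bor}}

\title[Integral Hodge decomposition for classifying stacks]
{Integral Hodge decomposition for the classifying stack of a reductive group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Totaro began the study of the Hodge and de Rham cohomology of the classifying stack $\rB G$ of a reductive group in small characteristic and over the integers. He asked how they are related to the cohomology of the topological space $\rB G(\C)$. Petrov proved that the Hodge spectral sequence of $\rB G$ degenerates over a field. Kubrak and Prikhodko proved that the de Rham Betti numbers in characteristic $p$ bound the topological Betti numbers mod $p$.

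We prove that the Hodge filtration of $\rB G$ splits over any Noetherian base ring, canonically and compatibly with products (Theorem \ref{hodge_intro}). Thus Hodge and de Rham cohomology are isomorphic rings, over $\Z$ and at all torsion primes. We then show that this ring is the second page of a multiplicative spectral sequence converging to the singular cohomology of $\rB G(\C)$ with the same coefficients (Theorem \ref{ss_intro}). Applications include a vanishing line and a torsion bound for the cohomology of symmetric powers of the coadjoint representation, and a formula for the mod $p$ \'etale motivic cohomology of $\rB G$ in characteristic $p$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper compares three cohomology rings attached to a reductive group $G$: the Hodge and de Rham cohomology of the stack $\rB G$, and the singular cohomology of $\rB G(\C)$. All base rings are commutative and Noetherian, and reductive group schemes have connected fibers.

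Let $G$ be a smooth affine group scheme over a ring $R$, with Lie algebra $\g$. Extending a theorem of Bott \cite{B}, Totaro \cite{T} proved that
\begin{equation}\label{bott}
H^q(\rB G,\Omega^j)\cong H^{q-j}(G,S^j\g^*).
\end{equation}
These groups form the first page of the Hodge spectral sequence, which converges to $H^*_{\dR}(\rB G/R)$. For a split reductive group, once the torsion primes of $G$ are inverted, the three cohomology rings are polynomial rings on generators of the same degrees \cite{T}. At a torsion prime there are two problems: to compare Hodge with de Rham cohomology, and to compare de Rham with singular cohomology.

The first problem has been approached by computing both rings. Over $\F_2$ this was done for orthogonal groups by Totaro \cite{T}, for $G_2$ and $\mathrm{Spin}(n)$ with $n\le 11$ by Primozic \cite{Pr}, and for $\mathrm{PGL}_{4m+2}$ and $\mathrm{PSO}_{4m+2}$ by Kubrak and Scavia \cite{KS}. The best general result known to us is due to Petrov \cite{P}. He used a Frobenius splitting of $\rB G$ to prove that the Hodge spectral sequence degenerates for every reductive group over a field of positive characteristic. This identifies the Hodge ring with the associated graded of the de Rham ring. It does not by itself identify the two rings. Nor does degeneration over all fields imply degeneration over $\Z$, where a differential can be a non-zero multiple of $p$.

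We solve the first problem over every base ring, and for a larger class of stacks. Call a smooth projective $R$-scheme \emph{diagonal} if each geometric fiber $X_s$ satisfies $H^q(X_s,\Omega^j)=0$ for $q\ne j$. Examples are $\Spec R$, flag schemes and smooth projective toric schemes.

\begin{theo}\label{hodge_intro}
Let $G$ be an extension of a finite \'etale group scheme by a reductive group scheme over $R$, acting on a diagonal $R$-scheme $X$. Then the de Rham algebra of $[X/G]$ is quasi-isomorphic, as a filtered dg algebra, to its associated graded. In particular, the Hodge spectral sequence degenerates, and there is an isomorphism of graded $R$-algebras
$$\bigoplus_n H^n_{\dR}([X/G]/R)\cong\bigoplus_n\bigoplus_{q+j=n}H^q([X/G],\Omega^j).$$
It splits the Hodge filtration and is functorial in the pair $(X,G)$.
\end{theo}

For $X=\Spec\Z$ this gives $H^n_{\dR}(\rB G/\Z)\cong\bigoplus_{s+2j=n}H^s(G,S^j\g^*)$, torsion included. In characteristic $p$, the action is not assumed to lift modulo $p^2$, and the stack is not assumed to be Frobenius split.

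Concerning the second problem, Totaro \cite{T} found that
$$\dim H^{32}_{\dR}(\rB\mathrm{Spin}(11)/\F_2)>\dim H^{32}(\rB\mathrm{Spin}(11)(\C),\F_2).$$
He suggested that the de Rham dimension is never the smaller one. Kubrak and Prikhodko \cite{KP} proved this, and Bhatt and Li \cite{BL} gave a second proof. Both proofs rest on integral $p$-adic Hodge theory. Our second theorem relates the two rings directly, and has the inequality as an immediate consequence.

\begin{theo}\label{ss_intro}
Let $G$ be a split reductive group over $\Z$ and let $R$ be a ring. There is a multiplicative first quadrant spectral sequence, with zero odd rows,
$$E_2^{s,2j}=H^s(G_R,S^j\g_R^*)\Longrightarrow H^{s+2j}(\rB G(\C),R).$$
With the grading by total degree, $E_2$ is isomorphic as an $R$-algebra to $H^*_{\dR}(\rB G_R/R)$.
\end{theo}

Both proofs use descent along $\rB B\to\rB G$, where $B$ is a Borel subgroup. The terms $[(G/B)^{n+1}/G]$ of the \v Cech nerve have Hodge cohomology only in bidegrees $(j,j)$. On each term the Hodge filtration is therefore opposite to the filtration by truncations. This gives a splitting on the level of cochains, which is strictly functorial and so descends. We then identify the integral Hodge cohomology of the nerve with its integral singular cohomology.

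Several ideas used here are old. Splitting by opposite filtrations and the simplicial treatment of $\rB G$ come from Deligne \cite{D}. Formality by truncation in the presence of purity is a standard device; for Tate motives in characteristic $p$ see Eberhardt and Kelly \cite{EK}. The Hodge cohomology of $\rB B$ was computed in \cite{T}. The topological descent spectral sequence for $\rB B\to\rB G$ is also standard; for the related comparison of $G$- and $T$-equivariant cohomology see Holm and Sjamaar \cite{HS}. The point of Theorem \ref{ss_intro} is the identification of its second page. We do not compute its differentials.

Here is the plan of the paper.

Section \ref{s:prelim} fixes the setting. Subsection \ref{ss:model} gives a functorial cochain model for de Rham cohomology, Subsection \ref{ss:descent} recalls descent, and Subsection \ref{ss:diagonal} collects facts on diagonal schemes.

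Section \ref{s:main} proves Theorem \ref{hodge_intro} (as Theorem \ref{hodge}) and Theorem \ref{ss_intro} (as Theorem \ref{ss}).

Section \ref{s:appl} gives the applications.

\section{Preliminaries on the cohomology of quotient stacks}\label{s:prelim}

We use the definitions of \cite{T}.

\subsection{Hodge and de Rham cohomology}\label{ss:model}

Let $\mathrm{Sm}_R$ be the category of smooth separated $R$-schemes of finite type, with the \'etale topology. Relative differential forms give a sheaf of dg algebras $\Omega^\bullet$ on this site. Let a smooth affine group scheme $G$ act on $X\in\mathrm{Sm}_R$. The cohomology of $[X/G]$ with coefficients in a sheaf, or in a bounded below complex of sheaves, is the cohomology of the simplicial scheme $[m]\mapsto X\times G^m$. It depends only on the stack. The sheaves $\Omega^j$ give Hodge cohomology, and the complex $\Omega^\bullet$ gives de Rham cohomology. Both commute with flat base change.

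Fix a conservative set of points of the site, and let $\mathcal G^\bullet$ be the associated cosimplicial Godement resolution. Let $D(X,G)$ be the total complex of
$$\Gamma(X\times G^m,\mathcal G^a\Omega^b),\qquad m,a,b\ge0,$$
with the Alexander--Whitney product. The terms with $b\ge j$ form the Hodge filtration $F^j$. Then $D(X,G)$ is a filtered dg algebra, strictly contravariant in $(X,G)$, and
$$H^n(D(X,G))=H^n_{\dR}([X/G]/R),\qquad H^n(\gr^jD(X,G))=H^{n-j}([X/G],\Omega^j).$$
The complex $F^j$ lies in degrees $\ge j$, so the filtration is finite in each degree. A filtered map is called a filtered quasi-isomorphism if it is a quasi-isomorphism on each $\gr^j$. It is then a quasi-isomorphism on each $F^j$.

We call the pair $(X,G)$ \emph{pure} if $H^q([X/G],\Omega^j)=0$ for $q\ne j$. Equivalently, $\gr^jD(X,G)$ has cohomology only in degree $2j$.

For a split torus $T$ with Lie algebra $\ft$, the Hodge cohomology ring of $\rB T$ is $S\ft^*$. It is generated by the first Chern classes of characters \cite{T}.

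\subsection{Descent}\label{ss:descent}

Let $E\in\mathrm{Sm}_R$ be a $G$-scheme which surjects onto $\Spec R$. For $V\in\mathrm{Sm}_R$, the projection $V\times E\to V$ has sections \'etale locally. Hence, for every sheaf $\mathcal F$, the complex $R\Gamma(V,\mathcal F)$ is the totalization of $R\Gamma(V\times E^{\bullet+1},\mathcal F)$. Taking $V=X\times G^m$, we obtain the same statement for $[X/G]$. In particular,
\begin{equation}\label{descent}
D(X,G)\longrightarrow\Tot D(X\times E^{\bullet+1},G)
\end{equation}
is a filtered quasi-isomorphism of dg algebras. Here $\Tot$ again carries the Alexander--Whitney product.

\subsection{Diagonal schemes}\label{ss:diagonal}

Let $X$ be diagonal. By cohomology and base change, $H^q(X,\Omega^b)=0$ for $q\ne b$, and $H^b(X,\Omega^b)$ is a finite projective module which commutes with arbitrary base change. Products of diagonal schemes are diagonal by the K\"unneth formula.

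A reductive group scheme $G^0$ splits after an \'etale cover of the base, and its scheme of Borel subgroups $\Bor(G^0)$ is smooth and projective (\cite{SGA3}, Expos\'e XXII). This scheme is diagonal, because a flag variety over any field has $H^q(\Omega^j)=0$ for $q\ne j$ (\cite{J}, II.6.18; see also \cite{T}).

\section{Hodge decomposition and comparison with topology}\label{s:main}

\begin{theo}\label{hodge}
Let $G$ be an extension of a finite \'etale group scheme by a reductive group scheme $G^0$ over $R$, acting on a diagonal scheme $X$. Then $D(X,G)$ and $\gr D(X,G)$ are connected by filtered quasi-isomorphisms of dg algebras. The resulting isomorphism between the de Rham and Hodge cohomology rings of $[X/G]$ splits the Hodge filtration and is functorial in $(X,G)$.
\end{theo}

\begin{proof}
We begin with pure pairs. For a complex $K$, let $\tau^{\le n}K$ be the subcomplex consisting of all elements of degree $<n$ and the cocycles of degree $n$. For a filtered dg algebra $D$ put
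$$P_j(D)=\tau^{\le 2j}F^jD,\qquad P(D)=\bigoplus_{j\ge0}P_j(D).$$
A product of cocycles is a cocycle, so $P_iP_j\subset P_{i+j}$. Thus $P(D)$ is a dg algebra, filtered by the sums $\bigoplus_{j\ge i}P_j$. The inclusions $P_j\subset D$ and the projections $P_j\to\gr^jD$ give maps of filtered dg algebras
\begin{equation}\label{roof}
D\longleftarrow P(D)\longrightarrow\gr D,
\end{equation}
which are strictly functorial in $D$.

\begin{lemma}\label{split}
If $D$ is the de Rham algebra of a pure pair, then both maps in \eqref{roof} are filtered quasi-isomorphisms.
\end{lemma}

\begin{proof}
On the $j$-th graded pieces both maps are the projection $P_j\to\gr^jD$. For $i>j$ the complex $\gr^iD$ has no cohomology in degrees $\le 2j+1$. The filtration is finite in each degree, so the same holds for $F^{j+1}D$. Hence $H^n(F^jD)\to H^n(\gr^jD)$ is bijective for $n\le 2j$. For $n>2j$ both $H^n(P_j)$ and $H^n(\gr^jD)$ vanish.
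\end{proof}

Next we produce enough pure pairs. In the following three lemmas, $B=T\ltimes U$ is a Borel subgroup of a split reductive group over $R$, and the roots of $U$ are called positive. Under conjugation, the weights of $T$ on $\mathcal O(U)$ are sums of negative roots, and the weight zero part is $R$.

The first lemma is contained in \cite{T}. We include the short proof.

\begin{lemma}\label{borel}
Restriction gives isomorphisms $H^q(\rB B,\Omega^a)\cong H^q(\rB T,\Omega^a)$. Thus these groups are $S^a\ft^*$ for $q=a$ and zero otherwise.
\end{lemma}

\begin{proof}
By \eqref{bott} we must compute $H^*(B,S^a\mathfrak b^*)$. Taking $T$-invariants is exact, so this is the cohomology of the weight zero part of the Hochschild complex $S^a\mathfrak b^*\otimes\mathcal O(U)^{\otimes\bullet}$. The weights of all tensor factors are sums of negative roots. The weight zero part is therefore the constant cosimplicial module $S^a\ft^*$.
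\end{proof}

\begin{lemma}\label{rigid}
If $B$ acts on a diagonal scheme $X$, then it acts trivially on $M=H^b(X,\Omega^b)$.
\end{lemma}

\begin{proof}
We first show that $T$ acts trivially. The weight summands of $M$ are finite projective and commute with base change. So we may work over an algebraically closed field, and it is enough to treat each cocharacter $\mathbb G_m\to T$.

We use the classical rigidity argument for the $\chi_y$-genus. The Lefschetz formula for torus actions holds in every characteristic \cite{N}. It expresses the equivariant Euler characteristic $\sum_b y^b\chi(X,\Omega^b)\in\Z[t^{\pm1}][y]$ as a sum, over the components $C$ of the fixed locus, of the terms
$$\int_C\operatorname{td}(C)\,\operatorname{ch}\Big(\sum_by^b\Omega^b_C\Big)\prod_i\frac{1+y\,t^{w_i}e^{\nu_i}}{1-t^{w_i}e^{\nu_i}}.$$
Here the $w_i\ne0$ are the weights of the conormal bundle of $C$, and the $\nu_i$ are its Chern roots. Each term has a finite limit as $t\to0$ and as $t\to\infty$. So the Laurent polynomial $\chi(X,\Omega^b)$ is constant. Since $X$ is diagonal, this polynomial is $(-1)^b$ times the character of $M$. Hence $T$ acts trivially.

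Now return to the ring $R$. The coaction $M\to M\otimes\mathcal O(U)$ is $T$-equivariant, so it lands in $M\otimes\mathcal O(U)^T=M\otimes1$. Hence $U$ acts trivially as well.
\end{proof}

\begin{lemma}\label{leray}
If $B$ acts on a diagonal scheme $X$, then $(X,B)$ is pure. The module $H^j([X/B],\Omega^j)$ has a finite filtration with graded pieces
$$S^a\ft^*\otimes H^b(X,\Omega^b),\qquad a+b=j.$$
The filtration is multiplicative and functorial in $X$. In particular, this module is finite projective and commutes with arbitrary base change.
\end{lemma}

\begin{proof}
The projections $f:X\times B^m\to B^m$ form a map of simplicial schemes. Filter $\Omega^j_{X\times B^m}$ by the images of $f^*\Omega^a_{B^m}\otimes\Omega^{j-a}_{X\times B^m}$. This filtration is multiplicative and respects the simplicial maps. Its graded pieces are
$$f^*\Omega^a_{B^m}\otimes\Omega^b_{X\times B^m/B^m},\qquad a+b=j.$$
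Such a piece has cohomology only in degree $b$, equal to $\Gamma(B^m,\Omega^a)\otimes H^b(X,\Omega^b)$.

The simplicial maps act on the second factor through the representation of $B$, which is trivial by Lemma \ref{rigid}. After totalizing over $m$, the piece therefore contributes
$$R\Gamma(\rB B,\Omega^a)\otimes H^b(X,\Omega^b)[-b].$$
By Lemma \ref{borel} this is $S^a\ft^*\otimes H^b(X,\Omega^b)$, placed in degree $a+b=j$. All pieces contribute in the same degree, and the assertions follow.
\end{proof}

Call a $G$-scheme $E$ \emph{admissible} if it is diagonal, surjects onto $\Spec R$, and $(X'\times E,G)$ is pure for every diagonal $G$-scheme $X'$. We claim that
$$E=\Bor(G^0)\times G/G^0$$
is admissible. It is diagonal and surjects onto $\Spec R$. Also
$$[X'\times E/G]=[X'\times\Bor(G^0)/G^0].$$
Purity can be checked after a faithfully flat extension of $R$, so we may assume that $G^0$ is split. The stack is then $[X'/B]$, and Lemma \ref{leray} proves the claim.

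Let $E$ be any admissible scheme, and put $D^n=D(X\times E^{n+1},G)$. Each of these pairs is pure. Apply \eqref{roof} to the cosimplicial algebra $D^\bullet$ and totalize. By Lemma \ref{split} and \eqref{descent}, all maps in
\begin{equation}\label{zigzag}
D(X,G)\to\Tot D^\bullet\leftarrow\Tot P(D^\bullet)\to\Tot\gr D^\bullet\leftarrow\gr D(X,G)
\end{equation}
are filtered quasi-isomorphisms of dg algebras. There is no convergence issue, since all sums involved are finite in each degree. On associated graded objects, the chain \eqref{zigzag} induces the identity of Hodge cohomology. So the Hodge spectral sequence degenerates, and \eqref{zigzag} gives a ring isomorphism which splits the Hodge filtration.

It remains to prove functoriality. Let $(X',G')\to(X,G)$ be a morphism of pairs as in the theorem. Let $E'$ be admissible for $G'$ and let $E$ be admissible for $G$. Then $E'\times E$ is admissible for $G'$. The two projections map the chains \eqref{zigzag} for $(X',G',E')$ and for $(X,G,E)$ to the chain for $(X',G',E'\times E)$. Hence the isomorphisms commute with pullback. Applied to the identity morphism, this also shows that they do not depend on $E$.
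\end{proof}

From now on, $G$ is a split reductive group over $\Z$, with a Borel subgroup $B=T\ltimes U$. Put
$$Y_n=[(G/B)^{n+1}/G]=[(G/B)^n/B],\qquad A^n_j=H^j(Y_n,\Omega^j).$$
Then $A^\bullet=\bigoplus_jA_j^\bullet$ is a cosimplicial graded ring. By Lemma \ref{leray}, each $A^n_j$ is free of finite rank, and the Hodge cohomology of $Y_n$ over $R$ is $A^n\otimes R$. For each $j$, the descent spectral sequence for $\Omega^j$ has a single row. It therefore gives isomorphisms, compatible with products,
\begin{equation}\label{cosimplicial}
H^{j+s}(\rB G_R,\Omega^j)\cong H^s(A_j^\bullet\otimes R).
\end{equation}

\begin{theo}\label{ss}
For every ring $R$ there is a multiplicative first quadrant spectral sequence, with zero odd rows,
$$E_2^{s,2j}=H^s(G_R,S^j\g_R^*)\Longrightarrow H^{s+2j}(\rB G(\C),R).$$
Its second page is isomorphic to $H^*_{\dR}(\rB G_R/R)$ as a graded $R$-algebra.
\end{theo}

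\begin{proof}
Let $Y_n(\C)$ be the Borel construction of $G(\C)$ acting on $(G/B)(\C)^{n+1}$. These spaces form the \v Cech nerve of the fiber bundle $\rB B(\C)\to\rB G(\C)$. Cohomological descent gives a multiplicative spectral sequence
\begin{equation}\label{topss}
E_1^{s,t}=H^t(Y_s(\C),R)\Longrightarrow H^{s+t}(\rB G(\C),R).
\end{equation}
The space $Y_n(\C)$ is a bundle over $\rB B(\C)\simeq\rB T(\C)$ with fiber $(G/B)(\C)^n$. So its integral cohomology is even and free of finite rank in each degree, and commutes with change of coefficients. By \eqref{cosimplicial}, \eqref{bott} and Theorem \ref{hodge}, it is enough to prove the following lemma.

\begin{lemma}\label{lattices}
There is an isomorphism of cosimplicial graded rings
$$\bigoplus_jA_j^\bullet\cong\bigoplus_jH^{2j}(Y_\bullet(\C),\Z).$$
\end{lemma}

\begin{proof}
Let $Y=[X/B]$, where $X$ is diagonal over $\Z$. Purity and Grothendieck's comparison theorem \cite{G}, applied to the terms $X\times B^m$, give
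$$H^j(Y,\Omega^j)\otimes\C\cong H^{2j}_{\dR}(Y_\C/\C)\cong H^{2j}(Y(\C),\C).$$
Multiply this map by $(2\pi\sqrt{-1})^{-j}$. The result is a ring isomorphism, natural for morphisms of such stacks. With the appropriate choice of $\sqrt{-1}$, it matches the Hodge and topological first Chern classes. We must show that for $Y=Y_n$ it also matches the two integral lattices.

Choose a reduced word of length $N$ for the longest element of the Weyl group, and let $Q_1,\dots,Q_N$ be the corresponding minimal parabolic subgroups. Consider the Bott--Samelson morphism
$$\pi:M=Q_1\times^B\dots\times^BQ_N/B\longrightarrow G/B$$
over $\Z$ (\cite{J}, II.13). It is $B$-equivariant and birational on every fiber over $\Spec\Z$. Forgetting the last factor repeatedly presents $M$ as a tower of $\mathbb P^1$-bundles. Each bundle has an equivariant section, obtained by setting the last factor equal to $1$. The sections define equivariant line bundles of degree one on the fibers. Put $Y'_n=[M^n/B]$.

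\smallskip
\noindent\textbf{Claim 1.} \emph{The two lattices agree for $Y'_n$.}

By the projective bundle formula, $M^n$ is diagonal, and its integral Hodge cohomology ring is generated by the first Chern classes of the line bundles above. These classes lift to $Y'_n$. By Lemma \ref{leray}, the Hodge cohomology ring of $Y'_n$ is generated by the lifts and by the first Chern classes of characters of $B$. By the Leray--Hirsch theorem, $H^*(Y'_n(\C),\Z)$ is torsion free and is generated by the first Chern classes of the same line bundles. This proves Claim 1.

\smallskip
\noindent\textbf{Claim 2.} \emph{In both theories, pullback from $Y_n$ to $Y'_n$ is injective with torsion free cokernel.}

Let $k$ be an algebraically closed field and let $d=nN$. The group $H^d((G/B)^n_k,\Omega^d)$ is generated by the class of any closed point. Choose a point over which $\pi^n$ is locally an isomorphism. Its class pulls back to the class of a point of $M^n_k$, which is non-zero. By Serre duality, the map
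$$H^b((G/B)^n_k,\Omega^b)\to H^b(M^n_k,\Omega^b)$$
is then injective for every $b$. This holds in all characteristics, so the corresponding map over $\Z$ is injective with torsion free cokernel. The filtration of Lemma \ref{leray} gives the same conclusion for the Hodge cohomology of $Y_n$ and $Y'_n$.

In topology, $\pi^n$ has degree one, so pullback is split injective by Poincar\'e duality. The Serre spectral sequences over $\rB B(\C)$ degenerate for parity reasons, and the same filtration argument applies. This proves Claim 2.

\smallskip
Regard $H^{2j}(Y_n(\C),\C)$ as a subspace of $H^{2j}(Y'_n(\C),\C)$. By Claim 2, each lattice of $Y_n$ is the intersection of this subspace with the corresponding lattice of $Y'_n$. By Claim 1, the two intersections coincide.
\end{proof}

Thus \eqref{topss} is the required spectral sequence.
\end{proof}

\section{Applications to group cohomology and characteristic classes}\label{s:appl}

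We keep the notation of Theorem \ref{ss}. Let $N=\dim G/B$. The \emph{torsion index} $t(G)$ is the positive generator of the image of the integration map $H^{2N}(\rB T(\C),\Z)\to\Z$ over $(G/B)(\C)$; see \cite{Dem}. Over a field of characteristic $p$, Totaro \cite{T} proved that $H^{>0}(G,S\g^*)$ vanishes exactly when $p$ is not a torsion prime. The next result bounds the groups in the remaining cases.

\begin{cor}\label{vanishing}
For every ring $R$, the group $H^s(G_R,S^j\g^*_R)$ is zero if $s>j$, and is killed by $t(G)$ if $s>0$. In particular, the torsion of $H^*_{\dR}(\rB G/\Z)$ is killed by $t(G)$.
\end{cor}

\begin{proof}
We use \eqref{cosimplicial}. Let $\rho$ be the rank of $T$, and let $w(z)=\sum_bz^b\operatorname{rk}H^b(G/B,\Omega^b)$. Then $w(0)=1$. By Lemma \ref{leray},
$$\sum_jz^j\operatorname{rk}A^n_j=(1-z)^{-\rho}w(z)^n.$$
Let $\bar A^\bullet_j$ be the normalized complex of $A_j^\bullet$. By the Dold--Kan correspondence, $A^n_j$ is the direct sum over $m$ of $\binom nm$ copies of $\bar A^m_j$. Hence $\bar A^m_j$ is free, and binomial inversion gives
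$$\sum_jz^j\operatorname{rk}\bar A^m_j=(1-z)^{-\rho}(w(z)-1)^m.$$
The right side is divisible by $z^m$. So $\bar A^m_j=0$ for $m>j$, which proves the vanishing.

For the torsion bound, identify $A^n$ with $H^*(Y_n(\C),\Z)$ by Lemma \ref{lattices}. Choose $u\in A^0_N$ with integral $t(G)$. For $n\ge1$, define $h:A^n_j\to A^{n-1}_j$ as follows: multiply by the pullback of $u$ from the zeroth flag, and then integrate over that flag. Let $\delta^i$ denote the coface maps. The projection formula gives $h\delta^0=t(G)$, and base change gives $h\delta^i=\delta^{i-1}h$ for $i\ge1$. So the differential $\delta=\sum(-1)^i\delta^i$ satisfies $h\delta+\delta h=t(G)$ in positive degrees. This identity persists after tensoring with $R$.

Finally, the groups with $s=0$ are torsion free over $\Z$. The last assertion now follows from Theorem \ref{hodge}.
\end{proof}

The inequality in the next corollary is the theorem of Kubrak and Prikhodko \cite{KP}.

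\begin{cor}\label{comparison}
For every prime $p$ and every $n$,
$$\dim H^n_{\dR}(\rB G_{\F_p}/\F_p)\ge\dim H^n(\rB G(\C),\F_p).$$
Equality holds for $n<6p-4$. If equality holds for all $n$, then the de Rham ring is isomorphic to the associated graded of $H^*(\rB G(\C),\F_p)$ for a multiplicative filtration.
\end{cor}

\begin{proof}
The inequality follows from Theorem \ref{ss}. Equality for all $n$ forces $E_2=E_\infty$, which gives the last assertion.

For the range of equality, note that only the differentials
$$d_{2r+1}:E^{s,2j}_{2r+1}\to E^{s+2r+1,\,2j-2r}_{2r+1},\qquad r\ge1,$$
can be non-zero. We claim that $d_{2r+1}=0$ unless $p-1$ divides $r$.

Choose a prime $\ell\ne p$ which is a primitive root modulo $p$. We use the unstable Adams operation \cite{W,F}: the $p$-completion of $\rB G(\C)$ has a self-map which is compatible, up to homotopy, with the self-map of the completed $\rB T(\C)$ induced by $t\mapsto t^\ell$. After replacing the map between these spaces by a fibration, we can make the square commute strictly. We obtain a self-map of the \v Cech nerve. The spaces involved are simply connected and of finite type, so the terms of this nerve are the $p$-completions of the $Y_s(\C)$. Hence the self-map acts on \eqref{topss} for $R=\F_p$.

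The ring $H^*(Y_s(\C),\Z_p)$ is torsion free. Rationally it is generated by the degree two classes of the $s+1$ copies of $\rB T(\C)$. So the self-map acts on the row $2j$ by $\ell^j$. It commutes with the differentials, and therefore $(\ell^r-1)d_{2r+1}=0$. This proves the claim.

If $d_{2r+1}\ne0$, its target is non-zero, so $j-r\ge s+2r+1$ by Corollary \ref{vanishing}. Thus $j\ge3r+1\ge3p-2$, and the source has total degree at least $6p-4$. No differential starts or ends in a smaller degree.
\end{proof}

Let $k$ be an algebraically closed field of characteristic $p$. On $\mathrm{Sm}_k$, let $\mathcal B^j$ and $\mathcal Z^j$ be the sheaves of exact and closed $j$-forms. Let $\Omega^j_{\log}$ be the sheaf of logarithmic forms. By Geisser and Levine \cite{GL}, the \'etale motivic complex $\Z/p(j)$ is $\Omega^j_{\log}[-j]$.

\begin{cor}\label{ordinary}
The stack $\rB G_k$ is ordinary in the sense of Bloch and Kato \cite{BK}, that is, $H^*(\rB G_k,\mathcal B^j)=0$ for all $j$. Moreover,
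$$H^n_{\text{\rm\'et}}(\rB G_k,\Z/p(j))\cong H^{n-2j}(G_{\F_p},S^j\g^*_{\F_p}).$$
These groups are finite, and they vanish unless $2j\le n\le 3j$.
\end{cor}

\begin{proof}
Let $\iota:\mathcal Z^j\to\Omega^j$ be the inclusion and let $C$ be the Cartier operator. We use the exact sequences of \'etale sheaves (\cite{I}, Chapter 0)
\begin{gather*}
0\to\mathcal B^j\to\mathcal Z^j\xrightarrow{C}\Omega^j\to0,\qquad
0\to\mathcal Z^j\xrightarrow{\iota}\Omega^j\to\mathcal B^{j+1}\to0,\\
0\to\Omega^j_{\log}\to\mathcal Z^j\xrightarrow{\iota-C}\Omega^j\to0.
\end{gather*}
Fix $m$, and let $Y$ and $Y'$ be the stacks $Y_m$ and $Y'_m$ over $k$. We prove by induction on $j$ that $\mathcal B^j$ has no cohomology on either stack. This is clear for $\mathcal B^0=0$.

Assume it for $j$. On both stacks, $C$ gives a semilinear bijection from $H^*(\mathcal Z^j)$ to $H^*(\Omega^j)$. So both are concentrated in degree $j$ and have the same finite dimension. On $Y'$, the space $H^j(\Omega^j)$ is spanned by products of first Chern classes, and these come from $H^j(\Omega^j_{\log})$. Hence $\iota$ is surjective on $H^j$, and therefore bijective.

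By Claim 2 in the proof of Lemma \ref{lattices}, pullback from $Y$ to $Y'$ is injective on $H^j(\Omega^j)$. Using $C$, it is also injective on $H^j(\mathcal Z^j)$. So on $Y$ the map $\iota$ is injective on $H^j$, and therefore bijective. Thus $\mathcal B^{j+1}$ has no cohomology on either stack, which completes the induction.

The operator $C\iota^{-1}$ is $p^{-1}$-linear and fixes products of first Chern classes. So it is given by $a\otimes\lambda\mapsto a\otimes\lambda^{1/p}$ on $H^j(Y'_m,\Omega^j)\otimes k$, and hence on the subspace $A^m_j\otimes k$. The map $\lambda\mapsto\lambda-\lambda^{1/p}$ of $k$ is surjective with kernel $\F_p$. The third exact sequence now gives
$$R\Gamma(Y,\Omega^j_{\log})=(A^m_j\otimes\F_p)[-j],$$
compatibly with the cosimplicial maps. Descent, \eqref{cosimplicial} and \eqref{bott} give the first two assertions. The last one follows from the finite rank of the $A^m_j$ and Corollary \ref{vanishing}.
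\end{proof}

For the projective linear groups the answer is an explicit complex of polynomials. Identify $\Spec R[c_1,\dots,c_n]$ with the space of monic polynomials of degree $n$, and let $\mathbb G_a=\Spec R[t]$ act by $f(z)\mapsto f(z-t)$. Give $c_i$ weight $i$ and $t$ weight $1$. This grades the Hochschild complex of the action.

\begin{cor}\label{pgl}
For every ring $R$ and all $n$ and $m$,
$$H^m_{\dR}(\rB\mathrm{PGL}_n/R)\cong\bigoplus_{s+2j=m}H^s(\mathbb G_a,R[c_1,\dots,c_n])_j,$$
where the subscript denotes the part of weight $j$.
\end{cor}

\begin{proof}
Adding scalar matrices makes $\mathfrak{gl}_n$ a $\mathbb G_a$-torsor over $\mathfrak{pgl}_n$. So the Hochschild complex $\mathcal O(\mathfrak{gl}_n)\otimes R[t]^{\otimes\bullet}$ is a graded $\mathrm{GL}_n$-equivariant resolution of $\mathcal O(\mathfrak{pgl}_n)$. Its terms have no higher $\mathrm{GL}_n$-cohomology by Corollary \ref{vanishing}, because $t(\mathrm{GL}_n)=1$. Their invariants are $R[c_1,\dots,c_n]\otimes R[t]^{\otimes\bullet}$, where the $c_i$ are the coefficients of the characteristic polynomial.

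The center $\mathbb G_m$ acts trivially and has no higher cohomology. So the cohomology of $\mathrm{GL}_n$ and of $\mathrm{PGL}_n$ with coefficients in $\mathcal O(\mathfrak{pgl}_n)$ is the same. Now apply \eqref{bott} and Theorem \ref{hodge}.
\end{proof}

Totaro's example shows that the spectral sequence of Theorem \ref{ss} has a non-zero differential for $\mathrm{Spin}(11)$ over $\F_2$. A formula for the differentials in terms of representations of $G$ would give an algebraic description of the Betti numbers of $\rB G(\C)$ at every prime. We leave this question open.

\end{document}
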